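# Linear equations in many variables from a multiplicative group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a field of characteristic $0$ and $\Gamma$ a subgroup of $(K^*)^n$ of rank $r$. We show that the nondegenerate solutions in $\Gamma$ of $a_1x_1+\cdots+a_nx_n=1$ lie in at most $c(r)^n$ cosets of the torsion subgroup. If $\Gamma$ has $r$ generators, there are at most $c(r)^n$ such solutions, and a cyclic group may already contain $2^{n-1}$. We deduce that the zero set of a simple linear recurrence sequence of order $n$ is a union of at most $(cn/\log n)^n$ arithmetic progressions. This is best possible apart from the value of $c$.

## 1. Introduction

Throughout, $K$ is algebraically closed of characteristic $0$, and $*$ denotes coordinatewise multiplication. Given $a_1,\ldots,a_n\in K^*$ and a subgroup $\Gamma$ of $(K^*)^n$, consider
$$a_1x_1+\cdots+a_nx_n=1,\qquad \mathbf x\in\Gamma. \tag{1.1}$$
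A solution is *nondegenerate* when every nonempty subsum on the left is nonzero. Let $A(n,r)$ be the largest possible number of nondegenerate solutions when $\Gamma$ has rank at most $r$. Evertse, Schlickewei and Schmidt [11] proved that $A(n,r)$ is finite and raised the question of its true order as a function of $n$. We show that, up to an exponential factor, the answer does not depend on the rank.

**Theorem 1.1.** *For each $r$ there is a constant $c(r)$ with the following property. If $\Gamma$ has rank at most $r$, the nondegenerate solutions of* (1.1) *lie in at most $c(r)^n$ cosets of the torsion subgroup of $\Gamma$.*

Permuting $\omega,\ldots,\omega^n$, where $\omega$ is a root of unity of large prime order, shows that $A(n,0)\ge n!$. Hence
$$A(n,0)\le A(n,r)\le c(r)^nA(n,0),\qquad \log A(n,r)\sim\log A(n,0)\quad(n\to\infty).$$
For fixed rank, then, superexponential growth comes from roots of unity alone. It disappears when the number of generators is bounded.

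**Theorem 1.2.** *If $\Gamma$ is generated by $r$ elements, then* (1.1) *has at most $c'(r)^n$ nondegenerate solutions, where $c'(r)$ depends only on $r$.*

Exponential growth does occur, even for $r=1$. Let $\omega_1,\ldots,\omega_{n-1}$ be roots of unity of distinct odd prime orders. For $z_j\in\langle\omega_j\rangle$ put $M_0=1$ and $M_j=-\omega_j^{-1}z_j^2M_{j-1}$. The equation
$$\sum_{j=1}^{n-1}(1+\omega_j^{-1})z_jM_{j-1}+M_{n-1}=1$$
is of type (1.1) with $\Gamma$ cyclic. If $z_j\in\{1,\omega_j\}$ for all $j$, its terms are the differences $M_{j-1}-M_j$ and $M_{n-1}$, and $M_j/M_{j-1}=-\omega_j^{\pm1}$. The $M_j$ are then linearly independent over $\mathbb Q$, so we obtain $2^{n-1}$ distinct nondegenerate solutions.

The estimate of [11] was $A(n,r)\le\exp((6n)^{3n}(r+1))$. Amoroso and Viada [1] replaced it by $(8n)^{4n^4(n+r+1)}$, which is the best published general bound known to us. For roots of unity, Evertse [9] obtained $A(n,0)\le(n+1)^{3(n+1)^2}$. Bloom, Sawin, Schildkraut and Zhelezov [7] recently showed that for large fixed $n$ the growth in $r$ is exponential.

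Our main application concerns the Skolem–Mahler–Lech theorem. A *simple* linear recurrence sequence of order $n$ has the form
$$u_k=a_1\alpha_1^k+\cdots+a_n\alpha_n^k\qquad(k\in\mathbb Z), \tag{1.2}$$
with $a_i\in K^*$ and distinct $\alpha_i\in K^*$. We count single integers as arithmetic progressions. Let $W(n)$ be the least number such that the zero set of every sequence (1.2) is a union of at most $W(n)$ arithmetic progressions. The bound $W(n)\le\exp((6n)^{3n})$ of [11] was reduced in [1] to $\exp(O(n^5\log n))$. For sequences that need not be simple there are the bounds of Schmidt [15] and of Amoroso and Viada [2], the latter doubly exponential. We determine $W(n)$ up to an exponential factor.

**Theorem 1.3.** *There are absolute constants $c,C>0$ such that for $n\ge2$*
$$\Big(\frac{cn}{\log n}\Big)^n\le W(n)\le\Big(\frac{Cn}{\log n}\Big)^n .$$

The usual induction removes one variable at a time, and even a polynomial loss at each step would give only $n^{O(n)}$. We instead split a problem of size $n$ into two problems whose sizes add up to $n+O(1)$. The first locates clusters of solutions and the second describes the solutions inside a cluster. This gives a nearly subadditive recursion of the kind studied by de Bruijn and Erdős [8]. The interval theorem of Evertse and Ferretti [10] is needed only for very unbalanced splittings, where its exponential cost is affordable. As in Theorem 2.1 of [11], we allow solutions to be perturbed by vectors of small height.

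Small solutions and roots of unity are both treated by averaging a Gram matrix over Galois conjugates. Here we use the scaling of Barthe [4] and Forster [12], and a height bound of Amoroso and Zannier [3].

*Remark.* Our constants grow quickly with $r$, so [1] remains stronger when $r$ is large compared with $n$. We do not determine $A(n,0)$, and we do not bound the isolated zeros of sequences with multiple roots. The examples for Theorem 1.3 are periodic. When no quotient $\alpha_i/\alpha_j$ is a root of unity, Theorem 1.2 bounds the number of zeros exponentially, but we do not claim that this is sharp: the examples of Bavencoffe and Bézivin [5] have quadratically many zeros.

## 2. Algebraic points

We regard $\overline{\mathbb Q}$ as a subfield of both $K$ and $\mathbb C$. Let $\mu$ be the group of roots of unity and $\mu_N$ its subgroup of order $N$. For a nonzero algebraic vector put
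$$h(\mathbf x)=\sum_v\log\max_i\|x_i\|_v,$$
where the $\|\cdot\|_v$ are the normalized absolute values of a number field containing the $x_i$. For $\alpha\ne0$ put $h(\alpha)=h(1,\alpha)$. Deleting coordinates does not increase $h$. We have $h(\mathbf x*\mathbf y)\le h(\mathbf x)+h(\mathbf y)$, and $h(\mathbf x)\le\sum h(x_i)$ when all $x_i\neq0$.

A *character* is a homomorphism $\chi:\mathbb Z^r\to\overline{\mathbb Q}^*$. We extend it to a homomorphism on $\mathbb Q^r$ when convenient. The function $\mathbf k\mapsto h(\chi(\mathbf k))$ extends to a seminorm $|\cdot|_\chi$ on $\mathbb R^r$.

We work with the homogeneous equation
$$a_1x_1+\cdots+a_nx_n=0,\qquad a_i\in\overline{\mathbb Q}. \tag{2.1}$$
A solution is now called nondegenerate if no proper nonempty subsum vanishes.

**Proposition 2.1.** *Let $G$ be a subgroup of $\{1\}\times\mu^{n-1}$ with $r\ge1$ generators. Then* (2.1) *has at most $C_0^{rn}$ nondegenerate solutions in $G$, where $C_0$ is absolute.*

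Let $\chi_1,\ldots,\chi_n$ be characters, and write $\boldsymbol\chi(\mathbf k)$ for the vector of their values. Put $i$ and $j$ in the same *class* if $\chi_i/\chi_j$ takes its values in $\mu$. Call $\mathbf k\in\mathbb Z^r$ *essential* if, for some $\boldsymbol\zeta\in\mu^n$, the vector $\boldsymbol\zeta*\boldsymbol\chi(\mathbf k)$ satisfies (2.1) while the subsum over some class is nonzero.

**Proposition 2.2.** *For $r\ge1$, the essential points lie in at most $c_1^n$ proper affine subspaces of $\mathbb R^r$.*

Here and below $c_1,c_2,\ldots$ depend only on $r$. Sections 3 and 4 derive the theorems from these propositions. Proposition 2.1 is proved in Sections 5 and 6, and Proposition 2.2 in Sections 7–10.

## 3. Specialization and deduction of Theorems 1.1 and 1.2

We prove Theorem 1.1 by induction on $r$, specializing as in [11, §3]. Take finitely many nondegenerate solutions in distinct torsion cosets. We may suppose that they generate a group of rank exactly $r\ge1$. Write them as $\boldsymbol\zeta_j*\boldsymbol\chi(\mathbf k_j)$, with distinct $\mathbf k_j\in\mathbb Z^r$ and homomorphisms $\chi_i:\mathbb Z^r\to K^*$. Some value $\alpha$ of some $\chi_i$ is not a root of unity.

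Form the finitely generated $\overline{\mathbb Q}$-algebra generated by the $a_i$, the values of the $\chi_i$, and the inverses of all nonempty subsums of our solutions. It has a $\overline{\mathbb Q}$-algebra homomorphism $\varphi$ to $\overline{\mathbb Q}$ with $\varphi(\alpha)\notin\mu$. For algebraic $\alpha$ this follows from the Nullstellensatz. For transcendental $\alpha$, Chevalley's theorem shows that all but finitely many algebraic numbers occur as $\varphi(\alpha)$.

Apply $\varphi$ and adjoin $a_{n+1}=-1$, $\chi_{n+1}=1$. The solutions remain nondegenerate and there are at least two classes, so every $\mathbf k_j$ is essential. Thus the $\mathbf k_j$ lie in $c_1^{n+1}$ proper affine subspaces. Divide the original solutions belonging to one subspace by one of their number. They become nondegenerate solutions of an equation (1.1) in a group of rank less than $r$. This completes the induction.

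In Theorem 1.2 the torsion subgroup is finite and has at most $r$ generators. The solutions in one of its cosets correspond to torsion solutions of an equation with new coefficients. Specialize these coefficients as above and apply Proposition 2.1. Together with Theorem 1.1 this gives the bound $c(r)^nC_0^{r(n+1)}$. ∎

## 4. Proof of Theorem 1.3

For a zero $k$ of (1.2), partition $\{1,\ldots,n\}$ into sets $I$ indexing minimal vanishing subsums, and put $i_0=\min I$. The vector $((\alpha_i/\alpha_{i_0})^k)_{i\in I\setminus\{i_0\}}$ is a nondegenerate solution of an equation (1.1) in a cyclic group. So it has at most $c'(1)^{|I|}$ possible values. Prescribing these vectors for all the sets $I$ defines an arithmetic progression consisting of zeros. Therefore
$$W(n)\le B_n\,c'(1)^n,$$
where $B_n$ is the number of partitions of an $n$-element set. Evaluating $\sum B_mx^m/m!=\exp(e^x-1)$ at $x=\log n$ gives $B_n\le(en/\log n)^n$.

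For the lower bound we may assume $n\ge8$. Put $b=\lfloor n/\log n\rfloor$, so that $2\le b\le n/2$. Write $n-b=m_1+\cdots+m_b$ with $1\le m_j\le n/b$. Set $a_j=-m_j$ for $j\le b$ and $a_i=1$ for $i>b$. Call a partition $P=(P_1,\ldots,P_b)$ *admissible* if $j\in P_j$ and $|P_j|=m_j+1$ for all $j$. Since $b^b\le e^n$, the number of admissible partitions is
$$\frac{(n-b)!}{m_1!\cdots m_b!}\ge\Big(\frac b{2e}\Big)^{n-b}\ge\Big(\frac b{2e^2}\Big)^n. \tag{4.1}$$

Assign to the admissible partitions distinct primes $p_P>n$, and let $\omega_P$ have order $p_P$. Put
$$\alpha_i=\prod_P\omega_P^{\,j(P,i)},\qquad\text{where } i\in P_{j(P,i)}.$$
Any two indices are separated by some $P$, so the $\alpha_i$ are distinct. Choose $k_P$ congruent to $1$ modulo $p_P$ and to $0$ modulo the other primes. Then $u_{k_P}=0$, since the $a_i$ sum to zero on each $P_j$.

Suppose that a progression of zeros contains $k_P$ and $k_Q$ with $P\ne Q$. It then contains $k_P+t(k_Q-k_P)$, where $t\equiv0\pmod{p_P}$ and $t\equiv1\pmod{p_Q}$. Hence
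$$\sum_{j,l}\Big(\sum_{i\in P_j\cap Q_l}a_i\Big)\omega_P^j\omega_Q^l=0 .$$
The numbers $\omega_P^j\omega_Q^l$ are linearly independent over $\mathbb Q$, so the $a_i$ sum to zero on $P_j\cap Q_j$. That set contains $j$, which forces $P_j=Q_j$ for every $j$, a contradiction. So at least as many progressions as admissible partitions are needed, and (4.1) finishes the proof. ∎

## 5. Averaging over conjugates

Write $\operatorname{sgn}z=z/|z|$. Let $F\subset E$ be number fields, both Galois over $\mathbb Q$. For $\beta\in E^*$ put
$$s(\beta)=\mathbb E_\tau\,\big|\,\mathbb E_{\sigma|\tau}\operatorname{sgn}\sigma\beta\,\big|.$$
The means are taken over $\tau\in\operatorname{Gal}(F/\mathbb Q)$ and over its extensions $\sigma$ to $E$.

When the coordinates are partitioned into blocks, the *components* of a vector are obtained by setting all coordinates outside one block equal to zero.

**Lemma 5.1.** *Let $H\subset\overline{\mathbb Q}^{\,n}$ be a hyperplane, and fix a partition into blocks. Let $\mathbf x(k)$, $k\in Z$, be vectors in $H$, each having a component outside $H$. Suppose that the component of $\mathbf x(k)$ in block $c$ is $g_c(k)\mathbf y_c(k)$, with $g_c(k)\in E^*$ and $\mathbf y_c(k)\in F^n$. Put $\varepsilon=10^{-6}n^{-10}$ and assume*
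$$h(g_c(k))\le\varepsilon,\qquad s\Big(\frac{g_c(k)\,g_{c'}(k')}{g_{c'}(k)\,g_c(k')}\Big)\le\varepsilon\quad(c\ne c',\ k\ne k').$$
*Then $|Z|\le64n^4$.*

*Proof.* Put $T=64n^2$ and suppose $|Z|=Tn^2+1$. If for some $c$ the family $(\mathbf y_c(k))_k$ does not contain $T$ disjoint bases of its span, remove the indices of a maximal collection of disjoint bases. This removes fewer than $Tn$ indices and lowers the dimension of that span, so it can happen at most $n$ times. We are left with a nonempty $Z$ for which each span $W_c$ has $T$ disjoint bases. Discard the blocks with $W_c=0$.

Write the $\mathbf y_c(k)$ in an $F$-rational basis of $W_c$, and put $d=\sum\dim W_c$. Since $\bigoplus W_c\not\subset H$, the vectors $\mathbf x(k)$ span a space of dimension less than $d$.

Fix $\tau$. For $\mathbf t\in\mathbb R^Z$ put
$$G_c=\sum_ke^{t_k}\,\tau\mathbf y_c(k)\,(\tau\mathbf y_c(k))^*,\qquad f(\mathbf t)=\sum_c\log\det G_c,$$
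where the superscript $*$ denotes the conjugate transpose. By the Cauchy–Binet formula, $\log\det G_c\ge\sum_{k\in B}t_k+\text{const}$ for each basis $B$ of $W_c$. Averaging over the disjoint bases shows that $f(\mathbf t)-\sum\theta_kt_k$ is bounded below, for certain $\theta_k\in[0,n/T]$.

A smooth function that is bounded below has points of arbitrarily small gradient. We may therefore choose $\mathbf t$ with all $\partial f/\partial t_k\le2n/T$. The vectors $\phi_c(k)=e^{t_k/2}G_c^{-1/2}\tau\mathbf y_c(k)$ then satisfy
$$\sum_k\phi_c(k)\phi_c(k)^*=I,\qquad\sum_c|\phi_c(k)|^2=\frac{\partial f}{\partial t_k}\le\frac1{32n}. \tag{5.1}$$

For $\sigma|\tau$, let $M_\sigma$ be the $d$-rowed matrix with columns $(\sigma g_c(k)\cdot\phi_c(k))_c$. Its rank is less than $d$. Let $M'_\sigma$ be obtained by replacing each $\sigma g_c(k)$ by $\operatorname{sgn}\sigma g_c(k)$. The diagonal blocks of $M'_\sigma M_\sigma'^{\,*}$ are identity matrices. In the Hilbert–Schmidt norm, therefore,
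$$\|M'_\sigma M_\sigma'^{\,*}-I\|^2=\sum_{c\ne c'}\sum_{k,k'}\langle\phi_c(k),\phi_c(k')\rangle\,\overline{\langle\phi_{c'}(k),\phi_{c'}(k')\rangle}\ \operatorname{sgn}\sigma\frac{g_c(k)g_{c'}(k')}{g_{c'}(k)g_c(k')}.$$
By (5.1), the terms with $k=k'$ contribute at most $d/(32n)\le1/32$. The inner products have modulus at most $1$ and depend only on $\tau$. So the mean over all $\sigma$ of the other terms is at most $n^2|Z|^2\varepsilon\le1/32$. For at least three quarters of the $\sigma$ the displayed quantity is thus at most $1/4$. For these $\sigma$, all $d$ singular values of $M'_\sigma$ are at least $1/\sqrt2$.

On the other hand, the mean of $\sum_{c,k}\big|\log|\sigma g_c(k)|\big|$ is at most $2n|Z|\varepsilon$. For at least three quarters of the $\sigma$ this sum is at most $10^{-3}n^{-5}$, and then $\|M_\sigma-M'_\sigma\|<1/2$ by (5.1). Some $M_\sigma$ therefore has rank $d$, a contradiction. ∎

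## 6. Roots of unity

We prove Proposition 2.1 by descending one prime at a time, an idea that goes back to Mann [13]. Let $\Sigma\subset G$ be a nonempty set of nondegenerate solutions and $V$ its linear span. Let $N$ be the exponent of the group generated by the quotients of elements of $\Sigma$. Write $\Pi(N)$ for the product of the primes $p\le n$ dividing $N$. We show by induction on $N$, for all equations at once, that
$$|\Sigma|\le A^{r\dim V}\,\Pi(N) \tag{6.1}$$
with an absolute constant $A$. This suffices because $\Pi(N)\le4^n$.

Nondegeneracy will be used in the following form.

(6.2) *For a partition into at least two blocks, no element of $\Sigma$ has all its components in $V$.*

The case $N=1$ is clear. Otherwise, after dividing by an element of $\Sigma$, we may suppose that $\Sigma$ contains the identity and generates $G$. Let $p^\nu\,\|\,N$ with $\nu\ge1$, let $\omega$ have order $p^\nu$, and put
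$$F=\mathbb Q(\mu_{N/p}),\qquad E=F(\omega).$$
Each $\mathbf x\in G$ is uniquely $\omega^{\mathbf b}*\mathbf y$, where $\omega^{\mathbf b}=(\omega^{b_i})$, $0\le b_i<p$ and $\mathbf y\in\mu_{N/p}^n$. The vectors $\mathbf b$ form a nonzero subspace $\mathcal B\subset\mathbb F_p^n$ of dimension at most $r$, on which $b_1=0$. Let $\Sigma_{\mathbf b}$ be the nonempty fibres of $\Sigma$, of which there are at least two, and let $V_{\mathbf b}$ be their spans. By induction,
$$|\Sigma_{\mathbf b}|\le A^{r\dim V_{\mathbf b}}\,\Pi(N/p). \tag{6.3}$$

**Lemma 6.1.** *For $s\ge0$, at most $(10^6(s+2)^{11})^r$ of the spaces $V_{\mathbf b}$, counted by their indices $\mathbf b$, have codimension at most $s$ in $V$.*

*Proof.* Let $\mathcal A$ be an affine subspace of $\mathcal B$ of positive dimension. We show that the relevant $\mathbf b\in\mathcal A$ lie in at most $10^6(s+2)^{11}$ proper affine subspaces of $\mathcal A$. The lemma follows on applying this at most $r$ times. If $p\le10^6(s+2)^{10}$, then $p$ parallel hyperplanes suffice, so assume that $p$ is larger.

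After multiplying $\Sigma$ by a fixed $\omega^{-\mathbf b^0}$, we may take $\mathcal A$ to be linear. Put $i,j$ in the same block if $b_i=b_j$ throughout $\mathcal A$. There are at least two blocks. Let $U$ be the span of the $F$-rational vectors of $V$ that are supported on a single block. Choose $F$-rational coordinates on $\overline{\mathbb Q}^{\,n}/U$, block by block. Then $\overline V=V/U$ contains no nonzero $F$-rational vector supported on a single block. The image $\overline V_{\mathbf b}$ of $V_{\mathbf b}$ is nonzero by (6.2), and $\omega^{-\mathbf b}*\overline V_{\mathbf b}$ is defined over $F$.

By setting coordinates equal to zero one at a time, cut $\overline V$ down to a space $V'$ of dimension $\min(s+1,\dim\overline V)$. For each relevant $\mathbf b$ the space $V'\cap\overline V_{\mathbf b}$ is nonzero. It is the intersection of $\overline V_{\mathbf b}$ with a coordinate subspace, so it contains a vector
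$$\mathbf z(\mathbf b)=\omega^{\mathbf b}*\mathbf y(\mathbf b)\ne0$$
with $\mathbf y(\mathbf b)$ rational over $F$. The nonzero components of $\mathbf z(\mathbf b)$ lie outside $V'$.

Express all coordinates on $V'$ in terms of $\dim V'$ of them. This defines $V'$ by linear forms $\ell_j$, each involving at most $s+2$ variables. Let $V'_j$ consist of the vectors of $V'$ on all of whose components $\ell_j$ vanishes. The intersection of the $V'_j$ contains no $\mathbf z(\mathbf b)$, and it is already the intersection of at most $s+1$ of them.

Fix one of these $j$, and consider the $\mathbf b$ with $\mathbf z(\mathbf b)\notin V'_j$. Take a maximal set $Z$ of them on which $b_c-b_{c'}$ is injective for every two blocks $c\neq c'$ occurring in $\ell_j$. For $p\nmid t$, the mean of the conjugates of $\omega^t$ over $F$ is $0$ or $-1/(p-1)$. So Lemma 5.1 applies to the variables of $\ell_j$ and gives $|Z|\le64(s+2)^4$. By maximality, all the $\mathbf b$ under consideration lie in at most $64(s+2)^6$ hyperplanes $b_c-b_{c'}=\text{const}$. Summing over $j$ proves the assertion. ∎

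It remains to deal with the fibres for which $V_{\mathbf b}=V$. In that case $\omega^{-\mathbf b}*V$ is defined over $F$. For $\mathbf b'\ne\mathbf b$, partition the coordinates by the values of $\mathbf b'-\mathbf b$. There are at least two blocks.

Suppose first that $\nu\ge2$ or $p>n$. Then any $n$ or fewer powers of $\omega$ with exponents distinct modulo $p$ are linearly independent over $F$. If $V_{\mathbf b}=V$, it follows that every element of another fibre $\Sigma_{\mathbf b'}$ has all its components in $V$, contrary to (6.2). So all codimensions are positive, and (6.3) gives
$$|\Sigma|\le A^{r\dim V}\Pi(N/p)\sum_{s\ge1}\big(10^6(s+2)^{11}A^{-s}\big)^r. \tag{6.4}$$
Choose $A$ so large that $\sum_{s\ge1}10^6(s+2)^{11}A^{-s}\le1$. Then (6.1) follows.

Suppose next that $\nu=1$ and $3\le p\le n$. At most one fibre spans $V$. Indeed, if $V_{\mathbf b}=V_{\mathbf b'}=V$, then multiplication by $\omega^{\mathbf b'-\mathbf b}$ changes the ratios of the nonzero Plücker coordinates of $V$ by $p$th roots of unity lying in $F$. These equal $1$. So this multiplication preserves $V$, and $V$ contains the components of all its vectors, contrary to (6.2). Hence the sum in (6.4) increases by at most $1$. As $\Pi(N)=p\,\Pi(N/p)$, we again get (6.1).

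We may always choose $p$ in one of these two ways unless $N=2$. In that case $|\Sigma|\le2^r$, and (6.1) is clear. This proves Proposition 2.1. ∎

## 7. Small solutions

We need a simple case of the equidistribution theorems of Mignotte [14] and Bilu [6], and include a proof. Implied constants in this section are absolute.

**Lemma 7.1.** *If $\theta\ne0$ has conjugates $\theta_1,\ldots,\theta_D$ over $\mathbb Q$, then*
$$\Big|\frac1D\sum_j\operatorname{sgn}\theta_j\Big|\ll\Big(h(\theta)+\frac{\log 2D}{D}\Big)^{1/2}.$$

*Proof.* We may assume $D\ge2$ and $h(\theta)\le1$. Put $z_j=\theta_j$ if $|\theta_j|\le1$, and $z_j=1/\overline\theta_j$ otherwise. With $t=1-1/D$,
$$\frac{|\theta_i-\theta_j|}{\max(1,|\theta_i|)\max(1,|\theta_j|)}\le|1-z_i\overline z_j|\le t^{-1/2}|1-tz_i\overline z_j|.$$
The discriminant of $\theta$ is a nonzero integer. Consequently
$$0\le2D^2h(\theta)+D+D\log D+\sum_{i,j}\log|1-tz_i\overline z_j|.$$
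The last sum equals $-\sum_{m\ge1}\frac{t^m}m|\sum_jz_j^m|^2$, which is at most $-t|\sum_jz_j|^2$. Finally, the mean of $|z_j-\operatorname{sgn}\theta_j|$ is at most that of $\big|\log|\theta_j|\big|$, hence at most $2h(\theta)$. ∎

The theorem of Amoroso and Zannier [3] implies that
$$h(\beta)\gg[F(\beta):F]^{-2} \tag{7.1}$$
for every abelian extension $F$ of $\mathbb Q$ and every $\beta\in\overline{\mathbb Q}^*\setminus\mu$.

**Lemma 7.2.** *If $F/\mathbb Q$ is abelian and $\beta\in E^*\setminus\mu$, then $s(\beta)\ll h(\beta)^{1/50}$.*

*Proof.* We may assume that $h=h(\beta)$ is small. By the Cauchy–Schwarz inequality,
$$s(\beta)^2\le\mathbb E_{\gamma\in\operatorname{Gal}(E/F)}\ \mathbb E_{\sigma\in\operatorname{Gal}(E/\mathbb Q)}\operatorname{sgn}\sigma(\beta/\gamma\beta).$$
Put $D=h^{-1/10}$. The number $\beta/\gamma\beta$ has height at most $2h$. If its degree is at least $D$, the inner mean is $\ll h^{1/25}$ by Lemma 7.1. Otherwise (7.1) over $\mathbb Q$ shows that it is one of the $O(D^3)$ roots of unity of degree less than $D$. By (7.1) over $F$, this happens for a proportion $\ll D^3h^{1/2}=h^{1/5}$ of the $\gamma$. ∎

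**Corollary 7.3.** *There is an absolute constant $c_0$ with the following property. Let $n\ge2$, and let $\|\cdot\|$ be a norm on $\mathbb R^r$ with $|\cdot|_{\chi_i}\le\|\cdot\|$ for all $i$. Then the essential points in a set of diameter at most $n^{-c_0}$ lie in at most $64n^6$ proper affine subspaces.*

*Proof.* Choose one character $\chi_c$ from each class. Take a maximal set $Z$ of these points such that $(\chi_c/\chi_{c'})(\mathbf k-\mathbf k')\notin\mu$ whenever $c\ne c'$ and $\mathbf k\ne\mathbf k'$. Fix $\mathbf k_0\in Z$ and absorb $\boldsymbol\chi(\mathbf k_0)$ into the coefficients.

Apply Lemma 5.1 with the classes as blocks, $g_c(\mathbf k)=\chi_c(\mathbf k-\mathbf k_0)$, and $F$ a cyclotomic field containing all roots of unity that occur. For large $c_0$ its hypotheses hold by Lemma 7.2, so $|Z|\le64n^4$. By maximality, each essential point $\mathbf k$ of our set satisfies $|\mathbf k-\mathbf k'|_{\chi_c/\chi_{c'}}=0$ for some $\mathbf k'\in Z$ and $c\ne c'$. Each such condition defines a proper affine subspace. ∎

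## 8. Large solutions

**Lemma 8.1.** *Let $V\subset\overline{\mathbb Q}^{\,n}$ be spanned by vectors of height at most $B$, where $B\ge1$. Then $V^\perp$, and the intersection of $V$ with any coordinate subspace, are spanned by vectors of height at most $n^2B$.*

*Proof.* The Plücker vector of $V$ has height at most $nB+\log n!\le n^2B$. The spaces in question are spanned by vectors of minimal support in $V^\perp$ or in $V$. By Cramer's rule, the nonzero coordinates of such a vector are, up to signs and a common factor, Plücker coordinates of $V$. ∎

We quote Theorem 1.2 of Evertse and Ferretti [10], combined with the description of the exceptional subspace in (1.7) of that paper.

**Proposition 8.2.** *Let $d\ge2$ and $0<\delta\le1$, and let $S$ be a finite set of places of a number field $F$. For $v\in S$ let $L_{1v},\ldots,L_{dv}$ be independent forms among $X_1,\ldots,X_d,X_1+\cdots+X_d$. Let $c_{iv}$ be reals with $\sum_ic_{iv}=0$ for each $v$ and $\sum_v\max_ic_{iv}\le1$. Put*
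$$H_Q(\mathbf x)=\prod_{v\in S}\max_i\big(\|L_{iv}(\mathbf x)\|_vQ^{-c_{iv}}\big)\prod_{v\notin S}\max_i\|x_i\|_v .$$
*Consider the $Q\ge d^{1/\delta}$ for which some $\mathbf x\in F^d$ without a vanishing nonempty subsum satisfies $H_Q(\mathbf x)\le Q^{-\delta}$. They lie in at most $10^52^{2d}d^{10}\delta^{-2}\log(6d/\delta)$ intervals $[Q_j,Q_j^{\Omega})$, where $\Omega=\delta^{-1}\log6d$.*

**Lemma 8.3.** *Let $n\ge2$ and $\boldsymbol\beta\in(\overline{\mathbb Q}^*)^n$. Consider the positive integers $t$ for which there is a nondegenerate relation $\sum\xi_i\beta_i^t=0$ with*
$$t\,h(\boldsymbol\beta)\ge2n^2(1+h(\boldsymbol\xi)).$$
*Then $\lfloor\log_2t\rfloor$ takes at most $C_1^n$ values, with $C_1$ absolute.*

*Proof.* For $n=2$ there are no such $t$, since $h(\boldsymbol\xi)=t\,h(\boldsymbol\beta)$. Let $d=n-1\ge2$ and $h=h(\boldsymbol\beta)>0$. It suffices to treat finitely many relations, all defined over one number field.

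Put $w_{iv}=\log\|\beta_i\|_v$, and let $S$ consist of the places where some $w_{iv}\neq0$. At each $v\in S$ omit one index with maximal $w_{iv}$, and let $\overline w_v$ be the mean of the remaining $w_{iv}$. The product formula gives $\sum_v\overline w_v=-h/d$. On the hyperplane $\sum x_i=0$ take the remaining coordinates, up to sign, as the forms at $v$, with weights
$$c_{iv}=(w_{iv}-\overline w_v)/(2h).$$
These satisfy the conditions of Proposition 8.2. For $x_i=\xi_i\beta_i^t$ and $Q=e^{2th}$ we have
$$\log H_Q(x_1,\ldots,x_d)\le h(\boldsymbol\xi)-th/d\le-th/(2n).$$
Take $\delta=1/(4n)$. Then $Q\ge d^{1/\delta}$, and Proposition 8.2 gives the result. ∎

**Lemma 8.4.** *Let $\|\cdot\|$ be a norm on $\mathbb R^r$ with $|\cdot|_{\chi_i}\le\|\cdot\|$ for all $i$, and fix $\mathbf k_0\in\mathbb Z^r$. Consider the $\mathbf k\in\mathbb Z^r$ for which there are $\boldsymbol\xi\in\overline{\mathbb Q}^{\,n}$ and $P\subset\{1,\ldots,n\}$ such that*

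(a) *$\boldsymbol\xi*\boldsymbol\chi(\mathbf k)$ satisfies* (2.1), *and the subsum over $P$ is nonzero;*

(b) *$|\mathbf k-\mathbf k_0|_{\chi_i/\chi_j}\ge\|\mathbf k-\mathbf k_0\|/(4n)$ for $i\in P$, $j\notin P$;*

(c) *$\|\mathbf k-\mathbf k_0\|\ge64n^4(1+h(\boldsymbol\xi))$.*

*Then $\lfloor\log_2\|\mathbf k-\mathbf k_0\|\rfloor$ takes at most $c_2^n$ values.*

*Proof.* Changing the $a_i$, we may take $\mathbf k_0=0$. Put $\varepsilon=1/(64n^4)$. Let $V_e$ be the span of all the vectors $\mathbf z=\boldsymbol\xi*\boldsymbol\chi(\mathbf k)$ as in the statement with $\|\mathbf k\|<2^e$. These vectors have height at most $2n2^e$. Let $g$ be the least integer with $2^g\ge2n^3/\varepsilon$. For all but at most $n(g+1)$ values of $e$ we have $V_{e+1}=V_{e-g}$.

Take such an $e$, and a solution with $2^e\le\|\mathbf k\|<2^{e+1}$. Then $V_{e-g}\ne0$, so $2^{e-g}\ge1$. By Lemma 8.1, $V_{e-g}^\perp$ is spanned by vectors of height at most $\varepsilon\|\mathbf k\|$. It contains $(a_i)$, so one of these vectors $\mathbf a'$ satisfies
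$$\sum_ia'_iz_i=0,\qquad\sum_{i\in P}a'_iz_i\ne0.$$
Discard the zero terms and split the first sum into minimal vanishing subsums. One of them has an index set $I$ meeting both $P$ and its complement. By (b), the subvector $\boldsymbol\chi_I(\mathbf k)$ has height at least $\|\mathbf k\|/(4n)$.

Fix a set of at most $(5/\varepsilon)^r$ rational vectors of norm at most $1$ that comes within $\varepsilon$ of every unit vector. Choose $\mathbf u$ in it within $\varepsilon$ of $\mathbf k/\|\mathbf k\|$, and put $t=\lfloor\|\mathbf k\|\rfloor$. Then $\|\mathbf k-t\mathbf u\|\le2\varepsilon\|\mathbf k\|$. Our subsum is $\sum_{i\in I}\xi'_i\beta_i^t$, where $\beta_i=\chi_i(\mathbf u)$ and $\xi'_i=a'_i\xi_i\chi_i(\mathbf k-t\mathbf u)$. We have
$$1+h(\boldsymbol\xi')\le4n\varepsilon\|\mathbf k\|,\qquad t\,h(\boldsymbol\beta)\ge\Big(\frac1{4n}-2n\varepsilon\Big)\|\mathbf k\|\ge\frac{\|\mathbf k\|}{8n}.$$
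So Lemma 8.3 applies. Summing over $I$ and $\mathbf u$ completes the proof. ∎

We shall use this lemma to count *cells*. Let a norm, a finite nonempty set $X\subset\mathbb Z^r$ and a number $R\ge1$ be given. For each $e\in\mathbb Z$, partition $\mathbb R^r$ according to the nearest point of a maximal $2^e/(2R)$-separated set. The parts have diameter at most $2^e/R$, and a ball of radius $2^{e+1}$ meets at most $(11R)^r$ of them. A *cell of level $e$* is the set of $\mathbf k\in\mathbb Z^r$ in one part that satisfy
$$2^e\le\operatorname{dist}(\mathbf k,X)<2^{e+1}.$$

## 9. A subadditive recursion

Fix a norm on $\mathbb R^r$ and put $q=9^r$. A *system* consists of $q$ conditions
$$\lambda_l(\boldsymbol\eta_l)=\sum_{i=1}^{m_l}a_{li}\,\xi_{li}\,\chi_{li}(\mathbf k)\ne0\qquad(l=1,\ldots,q). \tag{9.1}$$
Here $\lambda_l$ is a linear form in $d_l\ge1$ variables, $m_l\ge1$, and all coefficients are algebraic. The characters are required to satisfy
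$$|\mathbf u|_{\chi_{li}}\le\|\mathbf u\|,\qquad\max_l\min_i|\mathbf u|_{\chi_{li}}\ge\tfrac14\|\mathbf u\|\qquad(\mathbf u\in\mathbb R^r). \tag{9.2}$$
Condition (9.2) survives the deletion of characters, provided each equation keeps at least one.

The *size* of the system is $n=\sum(d_l+m_l)\ge2q$. A solution consists of an *exponent* $\mathbf k\in\mathbb Z^r$ and algebraic vectors $\boldsymbol\eta_l,\boldsymbol\xi_l$, in which zero coordinates are allowed. Its *weight* is
$$w=1+\max_lh(\boldsymbol\eta_l,\boldsymbol\xi_l).$$

Put $\rho(n)=\exp(c_3\sqrt n)$. We take $c_3$ so large that $\rho(n)\ge64n^4$ and
$$\rho(n)\ge20n^4\rho(t)\qquad\text{for } n>2q,\ \ t\le\max(2q,9n/10). \tag{9.3}$$
A *net* for a system of size $n$ is a finite nonempty set $X\subset\mathbb Z^r$ such that every solution satisfies $\operatorname{dist}(\mathbf k,X)\le\rho(n)w$.

**Proposition 9.1.** *Every system of size $n$ has a net with at most $c_4^n$ elements.*

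Let $G(n)$ be the supremum of the least cardinality of a net, over all norms and all systems of size at most $n$. In size $2q$ all $d_l$ and $m_l$ equal $1$. Two solutions then satisfy $|\mathbf k-\mathbf k'|_{\chi_{l1}}\le w+w'$ for every $l$, so $\|\mathbf k-\mathbf k'\|\le4(w+w')$. Choosing a solution whose weight is at most twice the infimum shows that $G(2q)=1$.

**Lemma 9.2.** *Let $n>2q$ and $2q\le s\le t\le\max(2q,9n/10)$ be integers, and assume $G(n-1)<\infty$. Every system of size $n$ has a net of cardinality at most*
$$e^{c_5\sqrt n}\max\Big\{c_2^n\,G(s)\,G(n+2q-1-t),\ \max_{s<\kappa\le t}G(\kappa)\,G(n+2q-\kappa)\Big\}. \tag{9.4}$$

*Proof.* Each construction below is performed in all $q$ equations, and we usually omit the subscript $l$.

*Step 1. Truncations.* Identify $\boldsymbol\eta$ with a polynomial in $T$ of degree less than $d$. Choose integers $1\le i\le m$, $1\le f\le d$ and $0\le\tau\le d^2$. Require that $\xi_j=0$ for $j>i$ and that $(T-\tau)^{d-f}$ divide $\boldsymbol\eta$. Use the remaining $f$ Taylor coefficients at $\tau$ as the variables of $\lambda$. This gives a system of size $\sum(i_l+f_l)$, which we call a *truncation*. There are at most $n^{4q}$ truncations.

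Choose a smallest net for each truncation of size at most $t$. Let $X_0$ be the union of the nets of those of size at most $s$, so that $1\le|X_0|\le n^{4q}G(s)$. Put $R=\rho(n)$ and form the cells for $X_0$ and $R$. Call a solution *remote* if $\operatorname{dist}(\mathbf k,X_0)>Rw$. We must add points to $X_0$ to serve the remote solutions.

*Step 2. The span of a cell.* Let $J$ be a cell of level $e$ containing exponents of remote solutions. Fix $\mathbf k_J\in J$ and put $B=2^e/R$. These solutions have $1\le w<2B$. Let $V$ be the span of their vectors
$$\big(\boldsymbol\eta,\ \boldsymbol\xi*\boldsymbol\chi(\mathbf k-\mathbf k_J)\big),$$
which have height at most $2nB$. Every $(\boldsymbol\eta,\mathbf z)\in V$ satisfies
$$\lambda(\boldsymbol\eta)=\sum_j a_jz_j\chi_j(\mathbf k_J). \tag{9.5}$$

Let $W_i$ be the space of those $\boldsymbol\eta$ that extend to some $(\boldsymbol\eta,\mathbf z)\in V$ with $z_j=0$ for all $j>i$. Then $W_0\subset\cdots\subset W_m$, and $\lambda$ vanishes on $W_0$. So each remote solution in $J$ has a unique index $i\ge1$ with $\boldsymbol\eta\in W_i\setminus W_{i-1}$.

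Fix a tuple $\mathbf i=(i_l)$ of indices that occurs, and put
$$f=d+1-\dim W_i,\qquad\kappa=\kappa(J,\mathbf i)=\sum_l(i_l+f_l).$$

*Step 3. Inside a cell the size drops to $n+2q-\kappa$.* Fix a basis of the linear forms vanishing on $W_{i-1}$. For each solution belonging to $(J,\mathbf i)$, some member $\lambda'$ of this basis has $\lambda'(\boldsymbol\eta)\ne0$. On $V$, the form $\lambda'(\boldsymbol\eta)$ vanishes whenever $z_i=\cdots=z_m=0$. It therefore equals $\sum_{j\ge i}b_jz_j$ for certain $b_j$, and the solution satisfies
$$\lambda'(\boldsymbol\eta)=\sum_{j\ge i}b_j\chi_j(-\mathbf k_J)\,\xi_j\,\chi_j(\mathbf k)\ne0.$$
On $W_i$ we can write $\lambda'$ in terms of $\dim W_i$ of the original coordinates of $\boldsymbol\eta$. We obtain a system of size
$$\sum_l\big((d_l+1-f_l)+(m_l-i_l+1)\big)=n+2q-\kappa.$$
The exponent is unchanged. The weight does not increase, since we have only deleted coordinates. There are at most $n^q$ choices of the forms $\lambda'_l$. So if $\kappa>2q$, the solutions belonging to $(J,\mathbf i)$ are served by at most $n^qG(n+2q-\kappa)$ points.

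*Step 4. The cell yields a solution of a truncation of size $\kappa$.* The space $W'=W_i\cap\ker\lambda$ has dimension $d-f$. If $W'\ne0$, its Wronskian is a nonzero polynomial of degree at most $d^2$. Hence there is an integer $\tau\in[0,d^2]$ such that no nonzero member of $W'$ is divisible by $(T-\tau)^{d-f}$.

By a dimension count, some nonzero $\boldsymbol\eta\in W_i$ is divisible by this power, and then $\lambda(\boldsymbol\eta)\ne0$. Thus $V$ contains a vector that obeys the conditions of Step 1 and has $\lambda(\boldsymbol\eta)\neq0$.

Passing to Taylor coefficients at $\tau$ increases heights by at most $\log\big(d(1+d^2)^d\big)\le n^2$. In the new coordinates $V$ is therefore spanned by vectors of height at most $4n^2B$. By Lemma 8.1 and (9.5), a truncation of size $\kappa$ has a solution with exponent $\mathbf k_J$ and weight at most $5n^4B$.

If $\kappa\le t$, then by (9.3) the net of this truncation contains a point $\mathbf x$ with
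$$\|\mathbf x-\mathbf k_J\|\le5n^4\rho(\kappa)B\le2^e/4. \tag{9.6}$$
Since $\operatorname{dist}(\mathbf k_J,X_0)\ge2^e$, we have $\mathbf x\notin X_0$. Thus $\kappa>s$ in every case, and Step 3 applies.

*Step 5. Counting cells.* If (9.6) holds, then
$$\tfrac34\,2^e\le\operatorname{dist}(\mathbf x,X_0)\le\tfrac94\,2^e.$$
So $\mathbf x$ leaves at most two choices for $e$, and at most $2(11R)^r$ for $J$. A given $\kappa\in(s,t]$ therefore occurs in at most $2n^{4q}(11R)^rG(\kappa)$ cells.

For $\kappa>t$ we count all cells containing remote solutions. Let $\mathbf k_0$ be a point of $X_0$ nearest to $\mathbf k$. By (9.2), one of the $q$ equations satisfies the hypotheses of Lemma 8.4, with $P$ indexing the coordinates of $\boldsymbol\eta$ and with trivial characters on $P$. So there are at most $q|X_0|c_2^n(11R)^r$ such cells.

Each cell has at most $n^q$ tuples $\mathbf i$. Adding to $X_0$ the points supplied by Step 3 gives (9.4). ∎

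*Proof of Proposition 9.1.* Taking $s=t=2q$ shows inductively that every $G(n)$ is finite. Put $\psi(n)=n-\sqrt n$. For $n\ge n_0=1000q^2$ take $s=\lfloor n/10\rfloor$ and $t=\lfloor9n/10\rfloor$. Since $\sqrt{0.1}+\sqrt{0.9}>1.26$, we have
$$\psi(\kappa)+\psi(n+2q-\kappa)\le\psi(n)-\sqrt n/10\qquad(s<\kappa\le t).$$
Also
$$\psi(s)+\psi(n+2q-1-t)\le\psi(n)-n/2 .$$
Choose $A\ge10c_5+2\log c_2$ so large that $G(n)\le e^{A\psi(n)}$ for $n<n_0$. By (9.4) and induction, this inequality holds for all $n$. ∎

## 10. Proof of Proposition 2.2

Let $N(n)$ be the supremum of the number of affine subspaces needed, over all equations with at most $n$ terms and all ranks from $1$ to $r$. Clearly $N(1)=0$. We shall prove
$$N(n)\le c_6^n\big(1+N(\lfloor n/2\rfloor)\big). \tag{10.1}$$
This gives $1+N(n)\le(2c_6)^{2n}$, as required.

For each essential point some minimal vanishing subsum meets two classes. At the cost of a factor $2^n$, we may therefore assume that there are at least two classes and that our solutions $\boldsymbol\zeta*\boldsymbol\chi(\mathbf k)$ are nondegenerate. Dividing by $\chi_1$ and changing $\boldsymbol\zeta$, we may also assume that $\chi_1=1$ and that characters in the same class are equal. Put
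$$\|\mathbf u\|=\max_{i,j}|\mathbf u|_{\chi_i/\chi_j}.$$

This seminorm is not identically zero. The image of $\mathbb Z^r$ under $\mathbf k\mapsto(\log\|\chi_i(\mathbf k)\|_v)_{i,v}$ is discrete. Hence the kernel of the seminorm is spanned by lattice points at which all the $\chi_i$ are roots of unity. We absorb these roots into $\boldsymbol\zeta$ and pass to a complementary lattice. Proper affine subspaces of the quotient have proper preimages, so we may assume that $\|\cdot\|$ is a norm.

Choose unit vectors $\mathbf u_1,\ldots,\mathbf u_q$, with $q=9^r$, such that every unit vector is within $1/4$ of one of them. For each $l$ some pair $j,j'$ has $|\mathbf u_l|_{\chi_j/\chi_{j'}}=1$. By the triangle inequality, for one member $j_l$ of this pair the set
$$I_l=\{i:\ |\mathbf u_l|_{\chi_i/\chi_{j_l}}\ge1/2\}$$
has at least $n/2$ elements. Let $P_l$ be the class of $j_l$, which is disjoint from $I_l$. The conditions
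$$-\sum_{i\in P_l}a_i\eta_{li}=\sum_{i\in I_l}a_i\,\xi_{li}\,(\chi_i/\chi_{j_l})(\mathbf k)\ne0\qquad(l=1,\ldots,q) \tag{10.2}$$
satisfy (9.2) and form a system of size at most $qn$. Let $X$ be a net for it with $|X|\le c_4^{qn}$, and put $R=64n^4\rho(qn)$.

The points with $\operatorname{dist}(\mathbf k,X)\le R$ are covered by at most $|X|(5Rn^{c_0})^r$ sets of diameter at most $n^{-c_0}$. By Corollary 7.3, the essential ones among them lie in at most $c_7^n$ proper affine subspaces.

Distribute the remaining points among the cells for $X$ and $R$. For such a point $\mathbf k$, let $\mathbf k_0\in X$ be nearest to it and put $\mathbf u=\mathbf k-\mathbf k_0$. For a suitable $j$, the $n$ numbers $|\mathbf u|_{\chi_i/\chi_j}$ include both $0$ and $\|\mathbf u\|$. They therefore leave a gap of length at least $\|\mathbf u\|/n$. The set $P$ of indices below the gap satisfies (b) of Lemma 8.4. Condition (a) holds by nondegeneracy, and (c) holds because $h(\boldsymbol\zeta)=0$. So at most
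$$|X|\,c_2^n(11R)^r\le c_8^n$$
cells occur.

Let $J$ be one of them, of level $e$. Fix $\mathbf k_J\in J$ and put $B=2^e/R>1/2$. Let $V$ be the span of the vectors $\boldsymbol\zeta*\boldsymbol\chi(\mathbf k-\mathbf k_J)$ coming from our solutions in $J$. They have height at most $2nB$, and every $\mathbf z\in V$ satisfies $\sum a_iz_i\chi_i(\mathbf k_J)=0$.

Suppose that for every $l$ the space $V$ contained a vector supported on $P_l\cup I_l$ with $\sum_{i\in P_l}a_iz_i\ne0$. By Lemma 8.1, the system (10.2) would have a solution with exponent $\mathbf k_J$ and weight at most $3n^3B$. This is impossible, since it gives
$$2^e\le\operatorname{dist}(\mathbf k_J,X)\le3n^3\rho(qn)B<2^e.$$

So for some $l$, the form $\sum_{i\in P_l}a_iz_i$ agrees on $V$ with a linear form in the coordinates outside $P_l\cup I_l$. All our solutions in $J$ therefore satisfy one equation of type (2.1) that omits the variables in $I_l$, and hence has at most $n/2$ terms. Its subsum over the class $P_l$ is a nonzero multiple of the original one, and so does not vanish. The corresponding points $\mathbf k$ are thus essential for the shorter equation, and they lie in at most $N(\lfloor n/2\rfloor)$ proper affine subspaces.

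This proves (10.1), and with it Proposition 2.2. ∎
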